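\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{formula}{Formula}
\newtheorem{lemma}{Lemma}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\Ex}{\mathbf{E}}

\begin{document}
\title{The Hodge classes on moduli of curves are asymptotically free}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Chern classes of the Hodge bundle generate a subring of the Chow ring of the moduli space of stable curves of genus $g$. Mumford's relation bounds its dimension in degree $d$ by the number of partitions of $d$ into odd parts, and homological stability shows that this bound is attained for $d\le g/3$. We prove that the bound is asymptotically attained up to degree $3g-g^{1/2+o(1)}$, and no further, together with the analogous statement for each bound on the torus rank (Theorem \ref{main}). For curves of compact type, we show that no new relation occurs below the degree of $\lambda_g=0$ (Theorem \ref{ct}). For smooth curves, we obtain asymptotic freeness up to twice the stable range (Theorem \ref{smooth}). The proofs use $\lambda_g\lambda_{g-1}$ evaluations to reduce the question to the combinatorics of partitions.
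\end{abstract}

\section*{Introduction}

The Chern classes $\lambda_1,\dots,\lambda_g$ of the Hodge bundle $\E$ live both on the moduli space of curves and on the moduli space of abelian varieties. On both they satisfy Mumford's relation $c(\E)c(\E^\vee)=1$ (\cite{Mum83}, \cite{EV02}). For abelian varieties, all the relations among them are known. There are no others on a toroidal compactification $\overline{\mathcal A}_g$, and on $\mathcal A_g$ one only adds $\lambda_g=0$ (\cite{vdG99}). The intermediate loci of bounded torus rank are treated in \cite{BFIM26}.

For curves there are more relations, if only because $\Mb_g$ has dimension $3g-3$, and one would like to know how many. Equivalently, one asks how much of the tautological ring of abelian varieties survives the Torelli pull-back, which is a principal tool in the study of cycles on $\mathcal A_g$ (\cite{COP25}, \cite{C26}). In low genus one can compute (\cite{Fab99b}). For general $g$, the only independence result we know of is that of Miller and Morita (\cite{Mil86}, \cite{Mor87}). Combined with homological stability (\cite{Har85}, \cite{Bol12}), it excludes new relations in degrees $d\le g/3$. This paper determines the asymptotic size of the ring in nearly all the remaining degrees.

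We work over $\mathbb C$, with rational coefficients. For $X\subset\Mb_g$ open, let $\Lambda^*(X)$ be the subring of the Chow ring generated by the $\lambda_i$. Mumford's relation says that $\ch_k=\ch_k(\E)$ vanishes for even $k>0$. Hence $\Lambda^*(X)$ is a quotient of the graded polynomial ring
$$P=\Q[\ch_1,\ch_3,\ch_5,\dots].$$
The dimension of $P_d$ is the number $q(d)$ of partitions of $d$ into odd parts.

For $0\le r\le g$, let $\M_g^{\le r}$ be the locus of stable curves whose dual graph has first Betti number at most $r$. The extreme cases are the curves of compact type, $\M_g^{\le0}=\M_g^{ct}$, and $\M_g^{\le g}=\Mb_g$.

\begin{theorem}\label{main}
There are constants $c,C>0$ such that, for all sufficiently large $g$, all $0\le r\le g$ and all $d\ge1$:
\begin{enumerate}
\item[(a)] if $d\le 2g+r-C\sqrt g\,\log^4 g$, then
$$\Big(1-\frac Cd\Big)\,q(d)\ \le\ \dim\Lambda^d(\M_g^{\le r})\ \le\ q(d);$$
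\item[(b)] if $d\ge 2g+r-c\sqrt g/\log g$, then $\dim\Lambda^d(\M_g^{\le r})\le\sqrt{q(d)}$.
\end{enumerate}
\end{theorem}

So the kernel of the Torelli pull-back to $\Mb_g$ is a negligible part of the tautological ring of $\overline{\mathcal A}_g$, until the degree comes within $g^{1/2+o(1)}$ of $\dim\Mb_g$.

\medskip
\noindent\textbf{Remark:} Integrals of $\lambda$ classes alone cannot prove this, since the pairing of $\Lambda^d(\Mb_g)$ with $\Lambda^{3g-3-d}(\Mb_g)$ has rank at most $q(3g-3-d)$. In particular, $\Lambda^*(\Mb_g)$ is not Gorenstein for large $g$. The same holds for $\Lambda^*(\M_g^{ct})$.
\medskip

On compact type we also locate the first new relation exactly.

\begin{theorem}\label{ct}
For every $g\ge2$, the map $P_d\to\Lambda^d(\M_g^{ct})$ is an isomorphism for $d\le g-1$. This range is optimal, since $\lambda_g=0$ on $\M_g^{ct}$.
\end{theorem}

The case of smooth curves behaves differently. There $\Lambda^*(\M_g)$ is the subring of the tautological ring $R^*(\M_g)$ generated by the odd $\kappa$ classes. The natural way to detect its elements is Faber's pairing (\cite{Fab99a}):
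$$R^d(\M_g)\times R^{g-2-d}(\M_g)\to\Q,\qquad(\alpha,\beta)\mapsto\int_{\Mb_g}\lambda_g\lambda_{g-1}\,\alpha\beta .$$
Define the \emph{length} of $Q\in P$ to be the largest number of factors in a monomial of $Q$.

\begin{theorem}\label{smooth}
\begin{enumerate}
\item[(a)] Let $Q\in P_d$ be non-zero, of length $\ell$. If $3(d+\ell)\le2g-4$, then $Q$ pairs non-trivially with $R^{g-2-d}(\M_g)$. In particular $Q\ne0$ on $\M_g$.
\item[(b)] There is a constant $C$ such that $\dim\Lambda^d(\M_g)\ge(1-C/d)\,q(d)$ for $1\le d\le\frac23g-C\sqrt g\,\log g$.
\item[(c)] For $\frac23g\le d\le g-2$, Faber's pairing has rank $O(d^{-1/4}q(d))$ on $\Lambda^d(\M_g)$.
\end{enumerate}
\end{theorem}

All three theorems hold in cohomology as well. They do not give a presentation of these rings: apart from Theorem \ref{ct}, the exact ideal of relations is left open. Also, Theorem \ref{smooth}(c) concerns the pairing only, which need not be perfect (\cite{Pix26}).

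\medskip

Detecting classes on products of smaller moduli spaces is a familiar idea. It goes back to Miller and Morita, and the closest precedent for our results is Pandharipande's computation of the $\kappa$ ring of pointed curves of compact type (\cite{Pan12}). If each factor of a monomial in the $\ch_k$ is detected on its own component, the method stops before degree $2g$. To reach $3g$, we use Faber's evaluation to detect two factors on one component, provided that one has more than twice the degree of the other. We then prove that the parts of almost every partition can be matched in this ratio with very little waste.

\section{The Ingredients}

Here we collect the formulas that we quote, turn Hodge integrals into polynomials dual to $P$, and state the combinatorial fact on which Theorem \ref{main} rests.

\subsection{Hodge Integrals}

Take the logarithmic derivative of the Chern polynomial of $\E$ and apply Mumford's relation. For odd $k$ this gives
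$$k!\,\ch_k=\sum_{i+j=k}(-1)^j\,i\,\lambda_i\lambda_j.$$
In genus $h$ we also have $\lambda_h^2=0$. Therefore:

\begin{formula}[\cite{Mum83}]\label{mum}
In genus $h\geq1$ we have $\ch_k=0$ for $k\ge2h$, and
$$(2h-1)!\,\ch_{2h-1}=(-1)^{h-1}\lambda_h\lambda_{h-1}.$$
For $h\ge2$,
$$(2h-3)!\,\lambda_h\ch_{2h-3}=(-1)^h\lambda_h\lambda_{h-1}\lambda_{h-2}.$$
\end{formula}

Recall that $\lambda_h$ vanishes on the divisor of curves with a non-separating node, and that $\lambda_h\lambda_{h-1}$ vanishes on the whole boundary of $\Mb_h$. On the interior $\M_h$, we have $\ch_k=B_{k+1}\kappa_k/(k+1)!$. For odd $k$ this is a non-zero multiple of $\kappa_k$ (\cite{Mum83}, \cite{Fab99a}).

For positive integers $a_1,\dots,a_n$, put
$$[a_1,\dots,a_n]:=\sum_{\sigma\in S_n}\ \prod_{\text{cycles }\gamma\text{ of }\sigma}\kappa_{\sum_{i\in\gamma}a_i},$$
and write $(x)_n=x(x+1)\cdots(x+n-1)$. The next formula was conjectured by Faber, who proved the case $n=1$ in \cite{Fab97}.

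\begin{formula}[\cite{GP98} with \cite{Giv01}; \cite{LX09}]\label{faber}
For $h\ge2$ and $a_1+\dots+a_n=h-2$,
$$\int_{\Mb_h}\lambda_h\lambda_{h-1}[a_1,\dots,a_n]=c_h\,\frac{(2h-2)_n}{\prod_i(2a_i+1)!!},$$
where $c_h=|B_{2h}|\big/\big(2^{2h-1}\,2h(2h-1)(2h-2)\big)>0$.
\end{formula}

\noindent\textbf{Remark:} With $\kappa_0=2h-2$, it follows that
\begin{equation}\label{two}
\int_{\Mb_h}\lambda_h\lambda_{h-1}\,\kappa_a\kappa_b>0\qquad\text{whenever } a,b\ge0,\ a+b=h-2 .
\end{equation}
This is clear if $a$ or $b$ is zero. Otherwise $\kappa_a\kappa_b=[a,b]-[a+b]$, and (\ref{two}) reduces to the inequality $(2a+2b+3)!!>(2a+1)!!\,(2b+1)!!$.

\begin{formula}[\cite{FP00}, Thm 4]\label{triple}
For $h\ge2$,
$$\int_{\Mb_h}\lambda_h\lambda_{h-1}\lambda_{h-2}=\frac1{2(2h-2)!}\,\frac{|B_{2h-2}|}{2h-2}\,\frac{|B_{2h}|}{2h}.$$
\end{formula}

\subsection{Test Functions}

Let $S=\Q[s_1,s_3,s_5,\dots]$, where $s_k$ has degree $k$. The pairing
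$$\langle Q,F\rangle=Q(\partial/\partial s_1,\partial/\partial s_3,\dots)F\,\big|_{s=0}$$
identifies $S_d$ with the dual of $P_d$. For a partition $\mu$ into odd parts, write $s^\mu=\prod_is_{\mu_i}$.

A \emph{block} of genus $h\ge1$ and degree $d$ is a class $\alpha$ of codimension $3h-2-d$ on $\Mb_{h,1}$. We assign it \emph{rank} $0$ if $\alpha$ is divisible by $\lambda_h$, and rank $h$ otherwise. Its \emph{test function} is
$$F_\alpha=\int_{\Mb_{h,1}}\alpha\,\exp\Big(\sum_k s_k\ch_k\Big)\ \in S_d,$$
so that $\langle Q,F_\alpha\rangle=\int\alpha\,Q$.

\begin{lemma}\label{glue}
Let $F\in S_d$ be the product of the test functions of some blocks, of total genus at most $g$ and total rank at most $r$. If $Q\in P_d$ vanishes in $H^*(\M_g^{\le r})$, then $\langle Q,F\rangle=0$.
\end{lemma}

\begin{proof}
Let the blocks be $\alpha_i$, of genera $h_i$. Attach one-pointed curves of these genera at fixed distinct points of a fixed smooth curve of genus $g-\sum h_i$, and stabilize. This defines a map
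$$\xi:Y=\prod_i\Mb_{h_i,1}\to\Mb_g.$$
The bundle $\xi^*\E$ is the sum of the Hodge bundles of the factors and a trivial bundle. Hence $\langle Q,F\rangle=\int_Y\xi^*Q\cdot\prod\alpha_i$.

For each block of rank $0$, let $Z_i\subset Y$ be the divisor where the $i$-th curve has a non-separating node. The complement of $\bigcup Z_i$ maps to $\M_g^{\le r}$, so $\xi^*Q$ vanishes on it. By \cite[Cor.~8.2.8]{Del74}, $\xi^*Q$ is a sum of classes pushed forward from the normalizations of the $Z_i$. Each of these is killed by the corresponding $\lambda_{h_i}$, which divides $\alpha_i$.
\end{proof}

Consequently $\dim\Lambda^d(\M_g^{\le r})$ is at least the dimension of the span of such products $F$, and this remains true in cohomology.

Order the monomials of $S$ lexicographically, the variables of larger index being the more significant. The leading monomial of a product is then the product of the leading monomials. We need three families of test functions.

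\begin{description}
\item[$w_k$,] for odd $k$, comes from $\alpha=\lambda_h\psi$ in genus $h=(k+3)/2$. It has degree $k$ and rank $0$. By Formulas \ref{mum} and \ref{triple}, its leading monomial is $s_k$.

\item[$f_{k,k'}$] is defined for odd $k$, when either $k'=0$, or $k'$ is odd and $k\ge2k'+3$. It comes from $\alpha=\psi^{h-1-k'}$ in genus $h=(k+1)/2$, and has degree $k+k'$. Its leading monomial is $s_ks_{k'}$, with the convention $s_0=1$.

Indeed, by Formula \ref{mum} no variable beyond $s_k$ appears. For $k'>0$, the coefficient of $s_ks_{k'}$ is a non-zero multiple of $\int_{\Mb_h}\lambda_h\lambda_{h-1}\kappa_{k'}\kappa_{h-2-k'}$. For $k'=0$, it is a non-zero multiple of $\int_{\Mb_{h,1}}\lambda_h\lambda_{h-1}\psi^{h-1}$. These integrals are non-zero by (\ref{two}) if $h\geq2$, and the last one is $1/24$ if $h=1$.

\item[$\theta_a$,] for $a\ge1$, comes from $\alpha=\lambda_h\psi^{h-1}$ in genus $h=a+1$. It has degree $a$ and rank $0$. By (\ref{two}), $\langle\lambda_a,\theta_a\rangle\ne0$.
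\end{description}

\subsection{Partitions into Odd Parts}

Let $p(d)$ be the number of all partitions of $d$.

\begin{formula}[\cite{HR18}]\label{hr}
$$p(d)\sim\frac{e^{\pi\sqrt{2d/3}}}{4\sqrt3\,d},\qquad q(d)\sim\frac{e^{\pi\sqrt{d/3}}}{4\cdot3^{1/4}\,d^{3/4}}.$$
\end{formula}

A \emph{matching} of a partition into odd parts is a division of its parts into \emph{groups}. A group is either a pair $(k,k')$ with $k\ge2k'+3$, or a single part, written $(k,0)$. We call $k$ the \emph{leader} of the group, and $k'$ its \emph{follower} when $k'>0$. The \emph{defect} of the group is
$$3\cdot\frac{k+1}2-(k+k')=\frac{k+3}2-k'>0.$$
It is the amount by which the degree of $f_{k,k'}$ falls short of three times its genus.

\begin{lemma}\label{match}
All but a fraction $O(1/d)$ of the partitions of $d$ into odd parts have the following properties:
\begin{enumerate}
\item the largest part and the number of parts are both $O(\sqrt d\,\log d)$;
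\item there is a matching of total defect $O(\sqrt d\,\log^4d)$.
\end{enumerate}
The implied constants are absolute.
\end{lemma}

\section{Proof of theorems}

\subsection{Matching Computation}

We begin by proving Lemma \ref{match}. Throughout, $d$ is large, and $k,x,y$ denote positive odd integers.

\subsubsection{The Set-up}

We use Fristedt's conditioning device (\cite{Fri93}). Put
$$\tau=\frac\pi{\sqrt{12d}},\qquad K=\frac{4\log d}\tau .$$
For $k\le d$, let $m_k$ be independent random variables with
$$\Pr(m_k=n)=(1-e^{-k\tau})e^{-nk\tau},\qquad n\geq0,$$
and put $m_k=0$ for $k>d$. For $k\le d$, the mean of $m_k$ is $\bar m_k=1/(e^{k\tau}-1)$.

Consider the partition with $m_k$ parts equal to $k$. Conditionally on having size $d$, it is uniformly distributed. We have
$$-\sum_k\log(1-e^{-k\tau})\le\sum_{n\ge1}\frac1{2n\sinh n\tau}\le\frac{\pi^2}{12\tau},\qquad \tau d+\frac{\pi^2}{12\tau}=\pi\sqrt{d/3}.$$
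So the probability of having size $d$ is at least $q(d)e^{-\pi\sqrt{d/3}}$, which has order $d^{-3/4}$ by Formula \ref{hr}. We may therefore discard any event of unconditional probability $O(d^{-2})$.

The probability that some part exceeds $K$ is at most $de^{-K\tau}=d^{-3}$. The number of parts $\ell=\sum m_k$ satisfies
$$\Ex\,e^{\tau\ell/2}=\prod_{k\le d}\frac{1-e^{-k\tau}}{1-e^{-(k-1/2)\tau}}\le\prod_{k\le d}\frac k{k-1/2}\le2d,$$
so $\Pr(\ell>2K)\le2d^{-3}$. This proves the first property in the lemma.

\subsubsection{The Strategy}

Let $T(x)=2x+3$. For an interval $I=[x,y)$ of odd integers, put $TI=[Tx,Ty)$. Let $m(I)$ be the number of parts lying in $I$, and $\bar m(I)$ its mean.

In a matching with no waste, the followers in $I$ would be attached exactly to the leaders in $TI$. The number of leaders in $I$ would then be
$$\alt(I):=\sum_{j\ge0}(-1)^j\,m(T^jI).$$
We first show that these numbers are never very negative. We then show that a greedy matching succeeds whenever this is the case.

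\subsubsection{The alternating counts}

We claim that there is an absolute constant $0<c_0\le1$ such that
\begin{equation}\label{mean}
\bar m(TI)\le\bar m(I),\qquad\Ex\,\alt(I)\ge c_0\,\bar m(I).
\end{equation}
Both statements are additive in $I$, so we may take $I=[k,k+2)=\{k\}$. We may also take $k\le d$, since otherwise all terms vanish. Then $TI=\{2k+3,2k+5\}$, and
$$\bar m(TI)\le\frac2{e^{2k\tau}-1}=\frac2{e^{k\tau}+1}\,\bar m_k .$$
This gives the first statement. It follows that $a_j=\bar m(T^jI)$ is non-increasing in $j$, and that $a_{j+1}\le\frac23a_j$ once $\tau\,T^jk\ge1$. Let $j\geq0$ be the least even integer with $\tau\,T^jk\ge1$. Then
$$\Ex\,\alt(I)\ge a_j-a_{j+1}\ge a_j/3 .$$
If $j=0$ we are done. Otherwise $T^{j-2}k=2^{j-2}(k+3)-3<1/\tau$. Each of the $2^j$ elements $n$ of $T^jI$ then satisfies
$$n<2^j(k+5)<6(1/\tau+3)\le12/\tau\le d.$$
The function $u/(e^u-1)$ is decreasing, so $\bar m_n\ge c_1/(n\tau)$ with $c_1=12/(e^{12}-1)$. Hence
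$$a_j\ge\frac{c_1}{(k+5)\tau}\ge\frac{c_1}{6k\tau}\ge\frac{c_1}6\,\bar m_k,$$
which proves (\ref{mean}).

Next we bound the fluctuations. Let $I=[x,y)$ and write $\alt(I)=\sum\epsilon_km_k$. For fixed $k$, the indices $j$ with $k\in T^jI$ are consecutive. Thus $|\epsilon_k|\le1$, and $\epsilon_k=0$ for $k<x$.

If $|t|(1+\bar m_k)\le1/4$, then
$$\log\Ex\,e^{tm_k}=-\log\big(1-\bar m_k(e^t-1)\big)\le t\,\bar m_k+4t^2\,\bar m_k(1+\bar m_k).$$
Here we used $-\log(1-u)\le u+u^2$ for $|u|\le1/2$. Put
$$M=1+\frac1{x\tau},\qquad J=1+\log_2d,\qquad t=\frac{c_0}{4MJ}.$$
We have $1+\bar m_k\le M$ for $k\ge x$, and at most $J$ of the intervals $T^jI$ meet $[1,d]$. By (\ref{mean}),
$$\log\Ex\,e^{-t\,\alt(I)}\le-t\,c_0\,\bar m(I)+4t^2MJ\,\bar m(I)=0 .$$
Therefore $\Pr\big(\alt(I)<-4\log d/t\big)\le d^{-4}$.

There are $O(d\log^2d)$ intervals with $y\le K+2$. After discarding an event of probability $O(d^{-2})$, we may thus assume that all parts are at most $K$, that $\ell\le2K$, and that
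\begin{equation}\label{drift}
\alt([x,y))\ge-D(x)\quad\text{for }x<y\le K+2,
\end{equation}
where $D(x)=C_1\big(1+\frac1{x\tau}\big)\log^2d$ and $C_1$ is an absolute constant.

\subsubsection{The greedy matching}

Go through the parts in decreasing order. If a part $k$ can be attached to a leader of size at least $Tk$ which has no follower yet, attach it to one. Otherwise make it a leader. Let $b(I)$ be the number of leaders in $I$, and put
$$U(x)=\#\{\text{leaders}\ge Tx\}-\#\{\text{followers}\ge x\}\ \ge0 .$$
We have $U(x)=0$ for $x>K$. If some leader has size $k$, then all leaders of size at least $Tk$ were already taken when it was considered, so $U(k)=0$. Finally, for every interval $I=[x,y)$,
\begin{equation}\label{flow}
m(I)+U(x)-U(y)=b(I)+b(TI).
\end{equation}

Suppose $U(x)>0$, and let $y>x$ be minimal with $U(y)=0$. Then $y\le K+2$, and $I=[x,y)$ contains no leader. The alternating sum of (\ref{flow}) over the intervals $T^jI$ gives
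$$\alt(I)+U(x)+\sum_{j\ge1}(-1)^j\big(U(T^jx)-U(T^jy)\big)=b(I)=0 .$$
Put $U^*(x)=\max_{y\ge x}U(y)$. By (\ref{drift}),
$$U(x)\le D(x)+\sum_{j\ge1}U^*(T^jx),$$
and this holds trivially when $U(x)=0$. The right side is non-increasing in $x$, so it also bounds $U^*(x)$.

Hence $V(x)=\sum_{j\ge0}U^*(T^jx)$ satisfies $V(x)\le D(x)+2V(Tx)$, and it vanishes for $x>K$. We iterate, using $T^jx\ge2^jx$:
$$U(x)\le V(x)\le C_1\log^2d\sum_{j\geq0,\ 2^j\le K/x}\Big(2^j+\frac1{x\tau}\Big)=O\Big(\frac{\log^3d}{x\tau}\Big).$$
Summing over $x\le K$ gives $\sum_xU(x)=O(\sqrt d\,\log^4d)$.

On the other hand, a leader $k$ contributes at least $(k-3)/4$ to $\sum_xU(x)$, and a follower $k'$ contributes $-(k'+1)/2$. So the total defect is at most
$$2\sum_xU(x)+3\ell=O(\sqrt d\,\log^4d).$$
This proves Lemma \ref{match}.\qed

\subsection{Stable Curves}

\subsubsection{The lower bound}

We prove Theorem \ref{main}(a). After enlarging $C$, the lower bound is empty for bounded $d$, so we assume that $d$ is large.

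Let $\mu$ be a partition of $d$ with the two properties of Lemma \ref{match}. Denote by $\mu_1$ its largest part, by $\ell$ its number of parts, and by $\delta$ the total defect of its matching. Choose a maximal collection of groups whose test functions $f_{k,k'}$ have total genus $r'\le r$. Let $F_\mu$ be the product of these $f_{k,k'}$ and of one factor $w_k$ for each remaining part $k$. The leading monomial of $F_\mu$ is $s^\mu$, and the total rank is at most $r$.

We check that the total genus is at most $g$. If all groups were chosen, it equals $r'\le r\le g$. Otherwise $r'>r-\mu_1$, by maximality. The chosen groups have total degree at least $3r'-\delta$, so the total genus is at most
$$r'+\frac{(d-3r'+\delta)+3\ell}2\ \le\ \frac{d-r+\mu_1+\delta+3\ell}2 .$$
Since $d\le3g$, we have $\mu_1+\delta+3\ell\le C\sqrt g\,\log^4g$ for a suitable absolute $C$. The hypothesis on $d$ then makes the right side at most $g$.

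The $F_\mu$ have distinct leading monomials, so they are linearly independent. There are $(1-O(1/d))\,q(d)$ of them, and Lemma \ref{glue} completes the proof.\qed

\subsubsection{The upper bound}

We prove Theorem \ref{main}(b) by counting generators of the whole tautological group, in the manner of Graber and Vakil (\cite{GV05}). We may assume $d\ge g$. Put $j=2g-3+r-d$.

By \cite[Prop.~2]{FP05}, a monomial of degree at least $\max(h,1)$ in the $\psi$ and $\kappa$ classes on $\Mb_{h,n}$ is a sum of tautological classes pushed forward from the boundary. The $\lambda$ classes are tautological. Hence $\Lambda^d(\M_g^{\le r})$ lies in the span of the decorated strata of codimension $d$ with the following properties:
\begin{itemize}
\item the graph $\Gamma$ has $b_1(\Gamma)\le r$;
\item each vertex $v$, of genus $g_v$ and valence $n_v$, carries a monomial of degree $d_v\le\max(g_v-1,0)$.
\end{itemize}
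As $d\ge g$, the graph has an edge, so all $n_v\ge1$. Put
$$\varepsilon_v=2g_v-3+n_v-d_v.$$
Then $\varepsilon_v=n_v-3$ if $g_v=0$, and $\varepsilon_v\ge g_v-2+n_v$ if $g_v>0$. So $\varepsilon_v\ge0$, with equality only for undecorated vertices of type $(g_v,n_v)=(0,3)$ or $(1,1)$. Moreover,
$$\sum_v\varepsilon_v=2g-3+b_1(\Gamma)-d\le j .$$
If $j<0$ there are no such strata, so assume $j\geq0$.

Call $v$ \emph{heavy} if $\varepsilon_v>0$. There are at most $j$ heavy vertices. Each has $n_v\le4\varepsilon_v$, $g_v\le\varepsilon_v+1$ and $d_v\le\varepsilon_v$.

Remove the heavy vertices from $\Gamma$, keeping the half-edges. This leaves at most $4j+1$ connected pieces, some of which may be bare edges. In each piece, the trivalent rational vertices (if any) form a connected graph, which specifies a point of some $\Mb_{b,n}$. Any two such points are joined by a chain of rational boundary curves, so they are rationally equivalent. The class of the stratum is therefore determined by:
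\begin{enumerate}
\item the genera and valences of the heavy vertices;
\item their decorations, which form a monomial with at most $j$ factors in at most $j^2+4j$ symbols;
\item the division of their at most $4j$ half-edges among the pieces;
\item the first Betti number and the number of elliptic leaves of each piece.
\end{enumerate}
Since $j\le2g$, these data can be recorded by $O(j+1)$ integers of size $g^{O(1)}$. Thus
$$\dim\Lambda^d(\M_g^{\le r})\le g^{C_2(j+1)}$$
for an absolute constant $C_2$. If $j\le c\sqrt g/\log g$ with $c<1/(2C_2)$, this is at most $e^{\sqrt g/2}$ for large $g$. By Formula \ref{hr} we have $q(d)\ge e^{\sqrt g}$ for large $g$, and Theorem \ref{main} follows.\qed

\subsection{Curves of Compact Type}

The function $w_1$ has degree $1$ and genus $2$, which is too costly for Theorem \ref{ct}. We replace its powers by the $\theta_a$.

Let $s^*$ be the point with coordinates $s_k=(k-1)!$. Since
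$$c(\E)=\exp\Big(\sum_{k\text{ odd}}(k-1)!\,\ch_k\Big),$$
we have $F(s^*)=\langle\lambda_d,F\rangle$ for $F\in S_d$. Therefore $\theta_a(s^*)\ne0$. For $k\ge3$, the genus $h=(k+3)/2$ of $w_k$ is at most $k$. Then $\lambda_h\lambda_k=0$ in genus $h$, and so $w_k(s^*)=0$.

Because $w_k$ has leading monomial $s_k$, the ring $S$ is freely generated by $s_1,w_3,w_5,\dots$. Evaluation at $s^*$ shows that
$$\theta_a\equiv\theta_a(s^*)\,s_1^a\pmod{(w_3,w_5,\dots)}.$$
Put $\theta_0=1$, and consider the products
$$\theta_a\,w_{k_1}\cdots w_{k_n},\qquad k_1\geq\dots\geq k_n\ge3\text{ odd},\quad a+\sum k_i=d.$$
Each is a non-zero multiple of $s_1^aw_{k_1}\cdots w_{k_n}$, plus terms with more than $n$ factors $w$. So they form a basis of $S_d$. Each has total rank $0$, and total genus at most $a+1+\sum k_i=d+1$.

If $d\le g-1$, Lemma \ref{glue} now shows that no non-zero element of $P_d$ vanishes on $\M_g^{ct}$. In degree $g$, the element $\lambda_g=\ch_1^g/g!+\cdots$ is non-zero in $P$. It vanishes on $\M_g^{ct}$ because it vanishes on $\mathcal A_g$ (\cite{vdG99}). This proves Theorem \ref{ct}.\qed

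\subsection{Smooth Curves}

Gluing is not available in $\M_g$. Instead, we find a product structure inside Formula \ref{faber}. After rescaling the variables, we may regard $s_k$ as dual to $\kappa_k$ rather than to $\ch_k$. Put
$$\Phi(\alpha)=c_g^{-1}\int_{\Mb_g}\lambda_g\lambda_{g-1}\,\alpha,\qquad d'=g-2-d.$$
Let $\mathcal T\subset S_d$ be the space of all polynomials $\Phi\big(\alpha\exp(\sum s_k\kappa_k)\big)$, where $\alpha$ is a $\kappa$ polynomial of degree $d'$.

\subsubsection{The generating function}

For a series $A(z)=1-\sum_{a\ge1}t_az^a$, the cycle decomposition of permutations gives
$$\mathcal K(A):=\exp\Big(-\sum_{k\ge1}\kappa_k\,[z^k]\log A\Big)=\sum_{n\ge0}\frac1{n!}\sum_{a_1,\dots,a_n}t_{a_1}\cdots t_{a_n}[a_1,\dots,a_n].$$
Let $\mathcal B$ be the linear map $z^a\mapsto z^a/(2a+1)!!$. Then Formula \ref{faber} reads
\begin{equation}\label{gen}
\Phi(\mathcal K(A))=[z^{g-2}]\,(\mathcal BA)^{-(2g-2)} .
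\end{equation}

Now take $A=\exp(-\sum_{k\text{ odd}}s_kz^k)=\sum A_iz^i$, where $A_i\in S_i$. Define power series in the $s_k$ by
$$\varphi_a=\sum_{i\ge0}\rho_i(a)A_i,\qquad\rho_i(a)=\frac1{(2a+3)(2a+5)\cdots(2a+2i+1)},$$
with $\rho_0=1$. The series $\varphi_a$ has constant term $1$ and linear part $-\sum\rho_k(a)s_k$.

Let $a_1+\dots+a_n=d'$. Apply (\ref{gen}) to $A\cdot(1-\sum\epsilon_iz^{a_i})$ and extract the coefficient of $\epsilon_1\cdots\epsilon_n$. Since $\mathcal K$ is multiplicative, we find that $\Phi\big([a_1,\dots,a_n]\exp(\sum s_k\kappa_k)\big)$ is a non-zero multiple of the degree $d$ part of
$$\varphi_{a_1}\cdots\varphi_{a_n}\,\varphi_0^{-(2g-2+n)} .$$
Put
$$W=\varphi_1^{d'}\varphi_0^{-(2g-2+d')},\qquad u_a=\varphi_a\varphi_0^{a-1}\varphi_1^{-a}.$$
The product above equals $Wu_{a_1}\cdots u_{a_n}$. As $u_1=1$, we may pad any list of indices with ones, and we conclude:
\begin{equation}\label{tests}
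\text{the degree $d$ part of }\ Wu_{a_1}\cdots u_{a_n}\ \text{ lies in $\mathcal T$ whenever }\sum a_i\le d'.
\end{equation}

\subsubsection{The linear terms}

The coefficient of $s_k$ in $u_a$ is $-M_{ak}$, where
$$M_{ak}=\rho_k(a)+(a-1)\rho_k(0)-a\rho_k(1).$$

\begin{lemma}\label{minor}
For every $j\ge1$, the square matrix $(M_{ak})$ with $a=2,\dots,j+1$ and $k=1,3,\dots,2j-1$ is invertible.
\end{lemma}

\begin{proof}
Otherwise, some non-trivial combination $\rho$ of $\rho_1,\rho_3,\dots,\rho_{2j-1}$ agrees with an affine function at $a=0,1,\dots,j+1$. By Rolle's theorem, $\rho''$ has distinct positive zeros $a_1,\dots,a_j$. The beta integral gives
$$\rho_k(a)=\frac1{2^k(k-1)!}\int_0^1t^{a+1/2}(1-t)^{k-1}\,dt.$$
Hence
$$\rho''(a)=\int_0^1t^{a+1/2}(\log t)^2\,R\big((1-t)^2\big)\,dt$$
for a non-zero polynomial $R$ of degree less than $j$.

The function $R((1-t)^2)$ changes sign at $n<j$ points of $(0,1)$. Choose a non-zero combination $G(t)$ of $t^{a_1},\dots,t^{a_{n+1}}$ which vanishes at these points. By Descartes' rule of signs, these zeros are simple and $G$ has no other positive zeros. So $G(t)R((1-t)^2)$ does not change sign on $(0,1)$, and it is not identically zero. But its integral against $t^{1/2}(\log t)^2$ is a combination of the $\rho''(a_i)$, hence zero. This is a contradiction.
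\end{proof}

\subsubsection{The pairing}

By Lemma \ref{minor}, for each odd $k$ there is a linear combination $v_k$ of the series $u_a-1$, $2\le a\le(k+3)/2$, whose linear part is $s_k$ plus a combination of variables of larger index.

Let $\mu$ be a partition of $d$ into $\ell$ odd parts. The condition $3(d+\ell)\le2g-4$ is equivalent to $\sum(\mu_i+3)/2\le d'$. When it holds, (\ref{tests}) shows that the degree $d$ part $G_\mu$ of $Wv_{\mu_1}\cdots v_{\mu_\ell}$ lies in $\mathcal T$.

Every monomial of this product has at least $\ell$ factors. Among those with exactly $\ell$ factors, all but $s^\mu$ have degree greater than $d$. Therefore
$$G_\mu=s^\mu+(\text{monomials with more than $\ell$ factors}).$$
If $Q$ has length $\ell$, and $\mu$ indexes a monomial of $Q$ with $\ell$ factors, then $\langle Q,G_\mu\rangle\ne0$. This proves Theorem \ref{smooth}(a). It holds in cohomology too, by the argument of Lemma \ref{glue}, since $\lambda_g\lambda_{g-1}$ vanishes on the boundary.

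Part (b) follows from (a) and the bound on the number of parts in Lemma \ref{match}. For (c), we have $d'\le d/2$. The rank of the pairing is thus at most $p(d')\le p(\lfloor d/2\rfloor)$, which is $O(d^{-1/4}q(d))$ by Formula \ref{hr}.\qed

\medskip
\noindent\textbf{Remark:} Part (c) also limits what tautological integrals can detect on $\Mb_g$. For large $g$ and $d=\lceil2g/3\rceil$, it provides a non-zero $Q\in P_d$ in the kernel of Faber's pairing. The class $\lambda_g\lambda_{g-1}Q$ has degree less than $8g/3$. It is a non-trivial combination of square-free monomials in $\lambda_1,\dots,\lambda_g$, so it is non-zero on $\overline{\mathcal A}_g$ (\cite{vdG99}). Yet its integral against every tautological class on $\Mb_g$ is zero.

\end{document}
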